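\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Hig}{\mathrm{Hig}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\El}{\mathrm{El}}
\newcommand{\Z}{\mathbb{Z}}

\title{Measure equivalence rigidity of the Higman groups\\ on four generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Higman's original group is superrigid for measure equivalence. More generally, let $G$ be presented by generators $a_i$ and relations $a_ia_{i+1}^{m_i}a_i^{-1}=a_{i+1}^{n_i}$, where $i\in\Z/4\Z$ and the nonzero integers $m_i,n_i$ satisfy $|m_i|\neq|n_i|$. Then the only countable groups measure equivalent to $G$ are those virtually isomorphic to it. This settles the case left open by Horbez and Huang, who treated five or more generators. We deduce that all free ergodic probability measure-preserving actions of Higman's group are $W^*$-superrigid. We also show that superrigidity fails when $|m_i|=|n_i|$ for all $i$, and we determine exactly which of these cyclic presentations with solvable Baumslag--Solitar relations define superrigid groups.
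\end{abstract}

\section{Introduction}

\subsection{Context and statement of the main theorems}

Given $k\ge4$ and a tuple $\sigma=((m_1,n_1),\dots,(m_k,n_k))$ of pairs of nonzero integers, set
\[\Hig_\sigma=\langle a_1,\dots,a_k\mid a_ia_{i+1}^{m_i}a_i^{-1}=a_{i+1}^{n_i},\ i\in\Z/k\Z\rangle .\]
When all pairs equal $(1,2)$ we write $\Hig_k$. The group $\Hig_4$ is the one constructed by Higman \cite{Hig} in 1951: it is infinite and has no proper subgroup of finite index. When $|m_i|\ne|n_i|$ for all $i$, one calls $\Hig_\sigma$ a \emph{generalized Higman group}.

A \emph{coupling} of two countable groups is a nonzero standard measure space with commuting, free, measure-preserving actions of the two groups, each with a fundamental domain of finite measure. Following Gromov, the groups are then called \emph{measure equivalent}. This holds in particular when they are \emph{virtually isomorphic}, that is, isomorphic after passing to finite-index subgroups and dividing by finite normal subgroups. A group is \emph{superrigid for measure equivalence} if every countable group measure equivalent to it is virtually isomorphic to it. Rigidity in measure equivalence began with Furman's work on higher rank lattices \cite{Fur}, and Kida proved superrigidity for mapping class groups \cite{Kid-me}.

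Horbez and Huang \cite{HH} proved that generalized Higman groups with $k\ge5$ are superrigid. They expected the same for $k=4$, but left this open. Their proof uses the action of $\Hig_\sigma$ on a $\mathrm{CAT}(-1)$ polygonal complex. For $k=4$ this complex is only $\mathrm{CAT}(0)$, and Martin showed that for $\Hig_4$ it contains uncountably many flats and fails to have isolated flats \cite[Theorem~F]{Mar}. We remove the restriction on $k$.

\begin{theo}\label{theo:main}
Let $k\ge4$, and assume that $|m_i|\neq|n_i|$ for every $i$. Then $\Hig_\sigma$ is superrigid for measure equivalence. In particular, so is Higman's group $\Hig_4$.
\end{theo}

Our contribution is the case $k=4$, for all values of the parameters. For $k\geq5$ we rely on \cite{HH}, here and in Theorem~\ref{theo:self} and Corollary~\ref{cor:consequences}.

Replacing $a_i$ by its inverse exchanges $m_i$ and $n_i$, so for generalized Higman groups we always arrange that $|m_i|<|n_i|$. The translations $\tau$ of $\Z/k\Z$ with $(m_{\tau(i)},n_{\tau(i)})=\pm(m_i,n_i)$ for all $i$ form a finite group $F_\sigma$, which acts on $\Hig_\sigma$ by permuting the generators. Let $\widehat{\Hig}_\sigma=\Hig_\sigma\rtimes F_\sigma$. Theorem~\ref{theo:main} is deduced from the following statement.

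\begin{theo}\label{theo:self}
Let $G=\Hig_\sigma$ be a generalized Higman group with $k\ge4$. Every coupling of $G$ with itself has a measurable $(G\times G)$-equivariant map to $\widehat{\Hig}_\sigma$, on which $G\times G$ acts by left and right multiplication.
\end{theo}

Horbez and Huang also raised the case where $|m_i|=|n_i|\ge2$. Our next theorem shows that superrigidity fails there, and that one such index can be enough to destroy it.

\begin{theo}\label{theo:flexible}
Let $k\ge4$. Assume that for some $i$ we have $|m_i|=|n_i|$, and that one of $m_{i-1},n_{i-1}$ divides the other. Then for every $d\ge3$, the group $\Hig_\sigma$ is measure equivalent to a finitely presented group which contains $\Z^d$ and is not virtually isomorphic to $\Hig_\sigma$.
\end{theo}

Together, Theorems~\ref{theo:main} and~\ref{theo:flexible} give the following.

\begin{cor}
Let $k\ge 4$, and assume that for every $i$ one of $m_i,n_i$ divides the other, as happens when all groups $\BS(m_i,n_i)$ are solvable. Then $\Hig_\sigma$ is superrigid for measure equivalence if and only if $|m_i|\ne|n_i|$ for every $i$.
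\end{cor}

\paragraph*{An open question.} We do not know whether the divisibility assumption can be removed from Theorem~\ref{theo:flexible}.

\subsection{Applications}

The applications obtained in \cite{HH} for $k\ge5$ now extend to four generators. Two free, ergodic, probability measure-preserving (p.m.p.) actions are \emph{$W^*$-equivalent} if their crossed product von Neumann algebras are isomorphic, and \emph{stably $W^*$-equivalent} if this holds up to amplification. These relations are implied by orbit equivalence and stable orbit equivalence, respectively. For virtual conjugacy, see \cite[Definition~1.3]{Kid-oe}.

\begin{cor}\label{cor:consequences}
Let $G=\Hig_\sigma$ be a generalized Higman group with $k\ge4$, and let $\hat G=\widehat{\Hig}_\sigma$.
\begin{enumerate}
\item If $G$ is a lattice in a locally compact second countable group $H$, then the inclusion $G\to\hat G$ extends to a continuous homomorphism $H\to\hat G$ with compact kernel.
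\item The automorphism group of any locally finite Cayley graph of $G$ embeds in $\hat G$.
\item If a free ergodic p.m.p.\ action of $G$ is stably $W^*$-equivalent to a free ergodic p.m.p.\ action of a countable group, then the actions are virtually conjugate. If $G=\Hig_k$ and the actions are $W^*$-equivalent, then they are conjugate.
\end{enumerate}
\end{cor}

\subsection{Ingredients of the proof}

We follow the general scheme of Kida \cite{Kid-me} and of Horbez and Huang \cite{HH}. One shows that a self coupling matches up the conjugates of the Baumslag--Solitar subgroups $\langle a_i,a_{i+1}\rangle$, and then that their intersection pattern has no unexpected symmetry. The second step was carried out in \cite{HH} for all $k\ge4$, and we quote it. The problem is the first step.

For $k=4$ the complex of $G$ embeds in a product of two trees $T_1\times T_2$. Seen through a coupling, each generator $a_i$ either fixes a vertex of $T_j$ or has a canonical set of one or two ends. This dichotomy goes back to Adams \cite{Ada}, and its use with commensurated subgroups to Kida \cite{Kid-BS}. We must show that all generators fix vertices in both trees. The main threat is that they behave like the generators of a product of two free groups, with $a_1,a_3$ moving only in one tree and $a_2,a_4$ only in the other.

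Unlike \cite{HH}, we do not look for a characterization of vertex stabilizers in terms of maximal amenable subgroupoids. We use the defining relations directly, in three ways.
\begin{itemize}
\item If $m_i$ divides $n_i$, then infinitely many powers of $a_{i+1}$ are conjugate under $\langle a_i\rangle$. An argument modelled on the Mautner phenomenon then rules out the product behaviour (Lemma~\ref{lem:mautner}).
\item If $m_i$ does not divide $n_i$, then the action on one of the trees is acylindrical (Lemma~\ref{lem:acyl}).
\item Once all generators are known to move in the same tree, the canonical ends of $a_{i+1}$ are among those of $a_i$. Since the indices form a cycle, the whole group preserves these ends, which is impossible.
\end{itemize}

\paragraph*{Structure of the paper.} Section~\ref{sec:background} collects background and quoted results. Section~\ref{sec:trees} studies the two trees, and Section~\ref{sec:fields} sets up the measurable tools. Theorems~\ref{theo:main} and~\ref{theo:self} are proved in Section~\ref{sec:me}, Corollary~\ref{cor:consequences} in Section~\ref{sec:w}, and Theorem~\ref{theo:flexible} in Section~\ref{sec:flexible}.

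\section{Background}\label{sec:background}

\subsection{Baumslag--Solitar subgroups and splittings}

In $\BS(m,n)=\langle t,a\mid ta^mt^{-1}=a^n\rangle$, the subgroups $\langle t\rangle$ and $\langle a\rangle$ are infinite and intersect trivially, and $\langle a\rangle$ is commensurated. The exponent sum in $t$ is a homomorphism to $\Z$. There is an \emph{affine action} on $\mathbb Q$, in which $t$ multiplies by $n/m$ and $a$ adds $1$. If $|m|,|n|\ge2$, the group contains a nonabelian free subgroup. If $m\mid n$, the subgroup $\langle t,a^m\rangle$ is a quotient of $\BS(1,n/m)$, so it is amenable.

Let $k\geq 4$ and $\sigma$ be arbitrary. Let $V_i$ be the copy of $\BS(m_i,n_i)$ with $t=a_i$ and $a=a_{i+1}$, and let $E_i=\langle a_i\rangle$. Form the amalgams
\[S_i=V_{i-1}*_{E_i}V_i,\qquad R_i=V_{i+1}*_{E_{i+2}}\cdots*_{E_{i-2}}V_{i-2},\]
the second of which has $k-2\geq 2$ factors. By normal forms, $a_{i-1}$ and $a_{i+1}$ freely generate a subgroup $L_i$ in each of them, which meets $E_i\subseteq S_i$ and $E_{i+2}\subseteq R_i$ trivially. As in \cite{Hig}, we get a splitting
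\begin{equation}\label{eq:splitting}
\Hig_\sigma=S_i*_{L_i}R_i
\end{equation}
in which $L_i$ has infinite index on both sides. In particular all these groups embed in $\Hig_\sigma$. Being built from Baumslag--Solitar groups by amalgamating over free groups, $\Hig_\sigma$ has cohomological dimension at most $2$. Hence it is torsion-free and does not contain $\Z^3$.

\paragraph*{Standing assumption.} From now until the end of Section~\ref{sec:w}, we let $k=4$ and $|m_i|<|n_i|$ for all $i$, and we write $G=\Hig_\sigma$ and $\hat G=\widehat{\Hig}_\sigma$.

\subsection{The square complex and the intersection graph}

Let $X$ be the square complex whose squares are the elements $g\in G$, whose edges are the cosets $gE_i$, and whose vertices are the cosets $gV_i$. We say that $gE_i$ and $gV_i$ have \emph{type} $i$. The sides of the square $g$ are $gE_1,\dots,gE_4$ in cyclic order, and $gE_i$ joins $gV_{i-1}$ to $gV_i$. The group $G$ acts by left multiplication, and $G_x$ denotes the stabilizer of $x$. Martin's \emph{intersection graph} $\Theta$ has vertex set $X^{(0)}$, with distinct vertices $x,y$ adjacent when $G_x\cap G_y\neq\{1\}$.

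The following statements are all proved in \cite{HH} with $k=4$ allowed: see Section~2.2, Lemma~2.4 and its proof, Lemma~2.9 and Theorem~4.2 there. For Higman's group, the first two are already in \cite{Mar}.

\begin{theo}[Horbez--Huang]\label{theo:HH}\leavevmode
\begin{enumerate}
\item The complex $X$ is a $\mathrm{CAT}(0)$ square complex.
\item For distinct vertices $x,y$, the group $G_x\cap G_y$ is cyclic. It is trivial if their combinatorial distance is at least $3$.
\item The group $\hat G$ is ICC: its nontrivial conjugacy classes are infinite.
\item The action of $G$ on $\Theta$ extends to an isomorphism $\hat G\to\Aut(\Theta)$.
\end{enumerate}
\end{theo}

\subsection{From self couplings to arbitrary couplings}

We use the following form of an argument of Furman \cite{Fur}, developed in \cite{MS,Kid-me}. See \cite[Section~2]{BFS}, and \cite[Section~1.2]{BFS} for couplings of locally compact groups.

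\begin{theo}\label{theo:furman}
Let $P$ be a finite-index subgroup of a countable ICC group $\hat P$. Assume that every self coupling of $P$ has a measurable $(P\times P)$-equivariant map to $\hat P$. Let $\Omega$ be a coupling of $P$ with a unimodular locally compact second countable group $H$.

Then there are a continuous homomorphism $\rho:H\to\hat P$, with compact kernel and finite-index image, and a measurable map $\Phi:\Omega\to\hat P$ such that $\Phi((g,h)\omega)=g\Phi(\omega)\rho(h)^{-1}$ almost everywhere.
\end{theo}

\section{The action on a product of two trees}\label{sec:trees}

We freely use the basic properties of hyperplanes in $\mathrm{CAT}(0)$ cube complexes \cite{Sag}. Opposite sides of a square of $X$ have types $i$ and $i+2$. So the types of the edges dual to a hyperplane all have the same parity, called the \emph{parity} of the hyperplane. Distinct hyperplanes of the same parity are disjoint.

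Let $T_1$ and $T_2$ be the trees dual to the odd and even hyperplanes, respectively. Indices of trees are read modulo $2$. The edges of $T_j$ are the hyperplanes of parity $j$, and there is an equivariant cellular surjection $\pi_j:X\to T_j$ which collapses the edges of the other parity. The distance between two vertices of $X$ is the number of hyperplanes separating them, so $(\pi_1,\pi_2)$ identifies $X$ with a subcomplex of $T_1\times T_2$. A square $e_1\times e_2$ belongs to $X$ exactly when the hyperplanes $e_1$ and $e_2$ cross.

Each edge of $T_j$ joins the image of a vertex of type $j$ or $j+1$ to the image of a vertex of type $j+2$ or $j+3$. This gives a $G$-invariant bipartition of $T_j$, so $G$ acts without inversion. The trees have no leaves. We write $\partial T_j$ for the space of ends of $T_j$. All segments are oriented.

\subsection{Stabilizers of segments}

Let $D_j$ be the countable set of pairs $(s,q)$, where $s$ is a segment of length $3$ in $T_j$ and $q$ is a vertex of $T_{j+1}$.

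\begin{lemma}\label{lem:free}
For $j=1,2$, there is a $G$-equivariant map $\kappa_j:T_1^{(0)}\times T_2^{(0)}\to X^{(0)}$ with $\pi_j\kappa_j(p_1,p_2)=p_j$. The action of $G$ on $D_j$ is free.
\end{lemma}

\begin{proof}
The fibre $C_j=\pi_j^{-1}(p_j)$ is a nonempty convex subcomplex, crossed only by hyperplanes of parity $j+1$. A hyperplane which separates the combinatorial projections to $C_j$ of two vertices of $C_{j+1}$ crosses both $C_1$ and $C_2$. There is no such hyperplane, so $C_{j+1}$ projects to a single vertex of $C_j$. Call it $\kappa_j(p_1,p_2)$.

Suppose that $g$ fixes $(s,q)\in D_j$. Applying $\kappa_j$ to $q$ and each endpoint of $s$, we get two vertices of $X$ fixed by $g$ at distance at least $3$. So $g=1$ by Theorem~\ref{theo:HH}(2).
\end{proof}

In the next proof we follow the growth of exponents across a flat strip. This idea comes from Martin's proof that the complex of Higman's group has no periodic flat \cite{Mar}.

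\begin{lemma}\label{lem:acyl}
If $m_i\nmid n_i$, then $G$ acts freely on the set of segments of length $5$ in $T_{i+1}$.
\end{lemma}

\begin{proof}
Relabelling cyclically, we assume that $i=1$. Suppose that $g\ne1$ fixes a segment $I\cong[0,5]$ of $T_2$. By Lemma~\ref{lem:free}, $g$ fixes no vertex of $T_1$, so it has an axis $\ell\subseteq T_1$. For each edge $e$ of $I$, the edges of $T_1$ that cross $e$ form a nonempty subtree, namely the image of the hyperplane $e$ under $\pi_1$. This subtree is $g$-invariant, so it contains $\ell$. Hence the strip $P=\ell\times I$ lies in $X$, and $\langle g\rangle$ acts cocompactly on it.

An interior edge $e$ of $P$ of type $r$ lies in two squares $u,u'\in G$ of $P$. Define its \emph{weight} $w(e)\geq1$ by $u^{-1}u'=a_r^{\pm w(e)}$. Weights are $g$-invariant, hence bounded.

Let $x$ be an interior vertex of $P$ of type $r$. Going around $x$ gives a relation
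\[a_r^{\alpha}\,a_{r+1}^{\beta}\,a_r^{\alpha'}\,a_{r+1}^{\beta'}=1\]
in $V_r$, whose exponents are, up to sign, the weights of the four edges at $x$. The exponent sum gives $\alpha'=-\alpha$. So the two edges of type $r$ at $x$ have the same weight, which we denote by $w(x)$. The affine action gives $\beta'=-(n_r/m_r)^\alpha\beta$. Writing $|n_r/m_r|=q/p$ in lowest terms, we get
\[\{|\beta|,|\beta'|\}=\{c\,p^{w(x)},\,c\,q^{w(x)}\}\quad\text{for some integer }c\ge1.\]
Call an edge of type $r+1$ at $x$ \emph{ascending} if its weight exceeds $w(x)$. Since $q\ge2$, at least one of the two is ascending. If $r=1$, then $p\ge2$ as well, and both are ascending. The other endpoint $x'$ of an ascending edge has type $r+1$, and if it is interior then $w(x')>w(x)$.

The lines $\ell\times\{s\}$, for $s=0,\dots,5$, consist alternately of edges of type $1$ and of edges of type $3$. Choose $s\in\{2,3\}$ for which the type is $3$, and a vertex of type $2$ on this line. Follow three successive ascending edges. The first has type $3$ and stays on the line. The second has type $4$ and leads to one of the lines $\ell\times\{s\pm1\}$, which are interior. The third has type $1$ and stays on that line. We are now at a vertex of type $1$, so the edge leading back to $\ell\times\{s\}$ is ascending. It ends at a vertex of type $2$ of larger weight than the initial one. Repeating this contradicts the boundedness of the weights.
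\end{proof}

\subsection{Amenability of boundary actions}

A standard Borel $G$-space $Z$ is \emph{Borel amenable} if there are Borel maps $\nu_n:Z\to\Prob(G)$ with $\|\nu_n(gz)-g\nu_n(z)\|_1\to0$ for all $g\in G$ and $z\in Z$. The following is the usual averaging along rays. Compare \cite[Corollary~5.13]{Duc} for the Roller boundary of Higman's complex.

\begin{cor}\label{cor:amenable}
The $G$-space $\partial T_1\times\partial T_2$ is Borel amenable. If $m_i\nmid n_i$, then so is $\partial T_{i+1}$.
\end{cor}

\begin{proof}
Let $Q_j$ be the set of segments of length $5$ in $T_j$, and fix a vertex $o$ of $T_j$. For $\xi\in\partial T_j$, let $\nu^j_n(\xi)\in\Prob(Q_j)$ be uniform on the first $n$ such segments along the ray $[o,\xi)$. Then $\|\nu^j_n(g\xi)-g\nu^j_n(\xi)\|_1\le2d(o,go)/n$. The action on $Q_1\times Q_2$ is free by Lemma~\ref{lem:free}. If $m_i\nmid n_i$, the action on $Q_{i+1}$ is free by Lemma~\ref{lem:acyl}. A free $G$-set has an equivariant map to $G$, and we push forward $\nu_n^1\otimes\nu_n^2$ or $\nu_n^{i+1}$ by this map.
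\end{proof}

\section{Equivariant fields over a coupling}\label{sec:fields}

Let $(\Omega,\eta)$ be a self coupling of $G$. To tell the two actions apart, we call the second copy of the group $\Gamma$. Let $Y$ and $Y'$ be fundamental domains for $G$ and $\Gamma$, respectively. All sets and maps are measurable, and null sets are ignored.

A \emph{domain} is a $G$-invariant subset $U\subseteq\Omega$. The formula $\mu(U)=\eta(U\cap Y)$ defines a finite $\Gamma$-invariant measure on domains. Given a standard Borel $G$-space $Z$, a \emph{field} in $Z$ over $U$ is a $G$-equivariant map $f:U\to Z$. It is \emph{invariant} under a subgroup $A\subseteq\Gamma$ if $U$ is $A$-invariant and $f(\gamma\omega)=f(\omega)$ for all $\gamma\in A$. A \emph{multifield} in $Z$ is a field over $\Omega$ of finite, possibly empty, subsets of $Z$ of uniformly bounded cardinality. A field over $U$ is regarded as a multifield which is empty outside $U$.

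\begin{lemma}\label{lem:proper}
Let $f$ be a multifield in a countable free $G$-set $D$. For almost every $\omega$, only finitely many $\gamma\in\Gamma$ satisfy $f(\gamma\omega)\cap f(\omega)\ne\emptyset$. In particular, if $f$ is invariant under an infinite subgroup of $\Gamma$, then $f$ is empty.
\end{lemma}

\begin{proof}
For $d\in D$, let $\Omega_d=\{\omega: d\in f(\omega)\}$. Computing its measure with each fundamental domain, and using freeness, we get
\[\int_{Y'}\#\{\gamma:\gamma y\in\Omega_d\}\,d\eta(y)=\int_Y\#\{g: g^{-1}d\in f(y)\}\,d\eta(y)\le\int_Y|f|\,d\eta<\infty.\]
So almost every $\Gamma$-orbit meets each $\Omega_d$ in a finite set.
\end{proof}

\subsection{Elliptic domains and canonical ends}

For $A\subseteq\Gamma$, let $\El_j(A)$ be the largest domain over which there is an $A$-invariant field of vertices of $T_j$. It exists because such fields can be patched over countable unions. Let $N_j(A)=\Omega\setminus\El_j(A)$. The next lemma is a version of the arguments of Adams \cite{Ada} and Kida \cite{Kid-BS}; see also \cite[Section~5]{HH}.

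\begin{lemma}\label{lem:ends}
Let $A\subseteq\Gamma$ be a subgroup, and let $j\in\{1,2\}$.
\begin{enumerate}
\item If there is an $A$-invariant field over $U$ of nonempty bounded subsets of $T_j^{(0)}$, or of probability measures on $T_j^{(0)}$, then $U\subseteq\El_j(A)$.
\item If $A$ is amenable, there is a unique $A$-invariant multifield $\Lambda_j(A)$ in $\partial T_j$ which is empty over $\El_j(A)$ and which, over $N_j(A)$, contains every $A$-invariant multifield in $\partial T_j$. Over $N_j(A)$ it consists of one or two points.
\item If $A$ is amenable and $\gamma\in\Gamma$ commensurates $A$, then $N_j(A)$ and $\Lambda_j(A)$ are $\gamma$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A probability measure on a countable set has finitely many atoms of maximal mass. A nonempty bounded set of vertices has a centre, which is a vertex or the midpoint of an edge. In the latter case the invariant bipartition selects an endpoint.

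(2) The set $\overline T_j=T_j^{(0)}\sqcup\partial T_j$ is a compact metrizable $G$-space. Indeed, orienting all edges towards a given point identifies it with the closed set of orientations in which each vertex has at most one outgoing edge. The fields in $\Prob(\overline T_j)$ over $\Omega$ form a nonempty weak-$*$ compact convex subset of the dual of $L^1(Y,C(\overline T_j))$, on which $\Gamma$ acts by continuous affine maps. So there is an $A$-invariant field $\nu$ in $\Prob(\overline T_j)$. By (1), it gives full mass to $\partial T_j$ over $N_j(A)$.

Over $N_j(A)$, any $A$-invariant field of finite measures on $\partial T_j$ is supported on at most two points. Indeed, where this fails, we can restrict the third power of the measure to distinct triples, normalize, and push forward by the median map, contradicting (1). Thus the $A$-invariant multifields in $\partial T_j$ which are empty over $\El_j(A)$ all have cardinality at most $2$. Their collection is closed under finite unions, and therefore under countable unions. So one of them maximizes $\int_Y|f|\,d\eta$, and it contains all the others. It is nonempty over $N_j(A)$, where it contains the support of $\nu$.

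(3) Let $A'\subseteq A$ have finite index. An $A'$-invariant multifield $f$ is contained in the $A$-invariant multifield $\omega\mapsto\bigcup_{\delta\in A'\backslash A}f(\delta\omega)$. Applying this to vertices and using (1) gives $N_j(A')=N_j(A)$. Applying it to ends then gives $\Lambda_j(A')=\Lambda_j(A)$. Finally, $\gamma$ carries the objects attached to $A$ to those attached to $\gamma A\gamma^{-1}$.
\end{proof}

In particular, viewing $E_i$ and $V_{i-1}$ as subgroups of $\Gamma$,
\begin{equation}\label{eq:comm}
N_j(E_i)\text{ and }\Lambda_j(E_i)\text{ are invariant under }V_{i-1}=\langle a_{i-1},a_i\rangle.
\end{equation}

\subsection{Free subgroups and amenable spaces}

A nonamenable group has no invariant field in an amenable space. We need a variant in which two free generators preserve different multifields.

\begin{lemma}\label{lem:disjoint}
Let $Z$ be a Borel amenable $G$-space, and let $u,v\in\Gamma$ freely generate a free group $F$. Let $f,f'$ be multifields in $Z$, invariant under $u$ and $v$ respectively. Then $f\cap f'$ is empty.
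\end{lemma}

\begin{proof}
Let $\nu_n:Z\to\Prob(G)$ witness amenability. Since $F$ has a fundamental domain in $\Omega$, there is a map $\theta:\Omega\to F$ with $\theta(\gamma\omega)=\gamma\theta(\omega)$ for $\gamma\in F$. For a multifield $\varphi$ in $Z$, define finite positive measures on $F$ by
\[b_n^\varphi(\omega)=\sum_{z\in\varphi(\omega)}\ \sum_{g\in G}\nu_n(z)(g)\,\delta_{\theta(g^{-1}\omega)},\qquad \beta_n^\varphi=\int_Yb_n^\varphi\,d\eta.\]
The total mass of $\beta_n^\varphi$ is $\int_Y|\varphi|\,d\eta$. For $h\in G$ we have
\[\|b_n^\varphi(h\omega)-b_n^\varphi(\omega)\|_1\le\sum_{z\in\varphi(\omega)}\|\nu_n(hz)-h\nu_n(z)\|_1\longrightarrow0.\]
As $f$ is $u$-invariant, $b_n^f(u\omega)=u\,b_n^f(\omega)$, so $u\beta_n^f=\int_{uY}b_n^f\,d\eta$. The set $uY$ is another fundamental domain for $G$, so there is a measure-preserving bijection $Y\to uY$ of the form $y\mapsto h_yy$ with $h_y\in G$. Dominated convergence now gives $\|u\beta_n^f-\beta_n^f\|_1\to0$.

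Let $F_u$ be the set of reduced words that do not begin with $u^{\pm1}$, and define $F_v$ likewise. The translates of $F_u$ under $\langle u\rangle$ are pairwise disjoint, so $\beta_n^f(F_u)\to0$. In the same way $\beta_n^{f'}(F_v)\to0$. Since $F=F_u\cup F_v$,
\[\int_Y|f\cap f'|\,d\eta=\beta_n^{f\cap f'}(F)\le\beta_n^f(F_u)+\beta_n^{f'}(F_v)\longrightarrow0.\qedhere\]
\end{proof}

\section{Measure equivalence rigidity on four generators}\label{sec:me}

We keep the notation of Section~\ref{sec:fields}, and view $E_i$ and $V_i$ as subgroups of $\Gamma$. The main step is the following.

\begin{prop}\label{prop:elliptic}
For every $i$, there is a $V_i$-invariant field of vertices of $X$ over $\Omega$.
\end{prop}

\subsection{Exploiting the Baumslag--Solitar relations}

\begin{lemma}\label{lem:propagate}
The domain $U_i=\El_1(E_i)\cap\El_2(E_i)$ is independent of $i$ and $\Gamma$-invariant.
\end{lemma}

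\begin{proof}
Let $p_1,p_2$ be $E_i$-invariant fields of vertices of $T_1,T_2$ over $U_i$, and fix $j$. For $\omega\in U_i$, consider the pairs $(s,p_{j+1}(\omega))$, where $s$ is the initial segment of length $3$ of a ray from $p_j(\omega)$ to a point of $\Lambda_j(E_{i+1})(\omega)$. By \eqref{eq:comm}, they form an $E_i$-invariant multifield in $D_j$. It is empty by Lemmas~\ref{lem:free} and~\ref{lem:proper}, so $U_i$ is disjoint from $N_j(E_{i+1})$.

Thus $U_i\subseteq U_{i+1}$ for all $i\in\Z/4\Z$, and these domains coincide. Their common value is invariant under every generator of $\Gamma$.
\end{proof}

The next lemma is the Mautner-type argument.

\begin{lemma}\label{lem:mautner}
If $m_i\mid n_i$, then $\El_j(E_i)\cap\El_{j+1}(E_{i+1})\subseteq\El_j(E_{i+1})$ for $j=1,2$.
\end{lemma}

\begin{proof}
Write $t=a_i$ and $\Lambda=\Lambda_j(E_{i+1})$. Suppose that
\[W=\El_j(E_i)\cap\El_{j+1}(E_{i+1})\cap N_j(E_{i+1})\]
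has positive measure. By \eqref{eq:comm}, $W$ is $t$-invariant and $\Lambda$ is $V_i$-invariant. Let $p$ be a $t$-invariant field of vertices of $T_j$ over $\El_j(E_i)$. Let $q$ be an $E_{i+1}$-invariant field of vertices of $T_{j+1}$ over $\El_{j+1}(E_{i+1})$.

For $\omega\in W$ and $R\in\mathbb N$, let $\Sigma_R(\omega)$ be the set of segments of length $3$ which lie along a ray from $p(\omega)$ to a point of $\Lambda(\omega)$, and start within distance $R$ of $p(\omega)$. This set has at most $2(R+1)$ elements, and $\Sigma_R(t\omega)=\Sigma_R(\omega)$.

By Poincar\'e recurrence, some nontrivial power $b$ of $a_{i+1}^{m_i}$ satisfies $\mu(W\cap b^{-1}W)>0$. For $\omega$ in this intersection we have $\Lambda(b\omega)=\Lambda(\omega)\ne\emptyset$, and two rays with the same end eventually coincide. We can therefore fix $R$ so that the domain
\[W'=\{\omega\in W\cap b^{-1}W:\ \Sigma_R(b\omega)\cap \Sigma_R(\omega)\ne\emptyset\}\]
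has positive measure. Let $f$ be the multifield in $D_j$ equal to $\Sigma_R(\omega)\times\{q(\omega)\}$ over $W$, and empty elsewhere.

For $r\ge0$, let $b_r=t^rbt^{-r}=b^{(n_i/m_i)^r}$. Since $n_i/m_i$ is an integer of absolute value at least $2$, these are pairwise distinct elements of $E_{i+1}$. Let $\omega=t^r\omega'$ with $\omega'\in W'$. Then both $\omega$ and $b_r\omega=t^rb\omega'$ lie in $W$, and
\[\Sigma_R(b_r\omega)\cap \Sigma_R(\omega)=\Sigma_R(b\omega')\cap \Sigma_R(\omega')\ne\emptyset,\qquad q(b_r\omega)=q(\omega).\]
So $f(b_r\omega)\cap f(\omega)\ne\emptyset$ for all $\omega\in t^rW'$. The domains $t^rW'$ all have the same positive measure, and $\mu$ is finite. Hence the points lying in infinitely many of them form a set of positive measure. This contradicts Lemma~\ref{lem:proper}.
\end{proof}

\begin{lemma}\label{lem:noregular}
Let $J\subseteq\{1,2\}$ be nonempty and such that $Z=\prod_{j\in J}\partial T_j$ is Borel amenable. If $m_{i-1}\nmid n_{i-1}$, or if $m_i\mid n_i$, then $\bigcap_{j\in J}N_j(E_i)$ is null.
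\end{lemma}

\begin{proof}
Call this intersection $W$. The multifield $f=\prod_{j\in J}\Lambda_j(E_i)$ in $Z$ is $V_{i-1}$-invariant, and nonempty over $W$. If $m_{i-1}\nmid n_{i-1}$, then $V_{i-1}$ contains a nonabelian free group, and Lemma~\ref{lem:disjoint} with $f'=f$ shows that $W$ is null.

Assume now that $m_i\mid n_i$. The group $B=\langle a_i,a_{i+1}^{m_i}\rangle$ is amenable, so we can set $f'=\prod_{j\in J}\Lambda_j(B)$. As $E_i\subseteq B$, we have $N_j(E_i)\subseteq N_j(B)$, so $f'$ is nonempty over $W$. By Lemma~\ref{lem:ends}(2) applied to $E_i$, we have $f'\subseteq f$ over $W$. On the other hand $f$ is invariant under $a_{i-1}$ and $f'$ is invariant under $a_{i+1}^{m_i}$. These two elements freely generate a subgroup of $L_i$, so $W$ is null by Lemma~\ref{lem:disjoint}.
\end{proof}

\subsection{Ellipticity of vertex stabilizers}

\begin{proof}[Proof of Proposition~\ref{prop:elliptic}]
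We first show that the domain $U_i$ of Lemma~\ref{lem:propagate} is all of $\Omega$. Otherwise its complement is again a coupling, and after restricting to it we have
\begin{equation}\label{eq:cover}
\El_j(E_i)\subseteq N_{j+1}(E_i)\quad\text{for all }i,j.
\end{equation}
Combined with Lemma~\ref{lem:mautner}, this gives
\begin{equation}\label{eq:step}
\El_j(E_i)\subseteq N_{j+1}(E_{i+1})\quad\text{whenever }m_i\mid n_i.
\end{equation}

\emph{Step 1. After a further restriction to an invariant subset of positive measure, there is $j$ such that $N_j(E_i)=\Omega$ for all $i$.}

Assume first that $m_i\mid n_i$ for every $i$. By Corollary~\ref{cor:amenable} and Lemma~\ref{lem:noregular} with $J=\{1,2\}$, the inclusions \eqref{eq:cover} are equalities. So \eqref{eq:step} says that $N_j(E_i)\subseteq N_j(E_{i+1})$ for all $i,j$. Hence $N_j(E_i)$ is independent of $i$, and therefore $\Gamma$-invariant. For some $j$ it has positive measure, and we restrict to it.

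Otherwise we can relabel so that $m_1\nmid n_1$. Then $\partial T_2$ is Borel amenable by Corollary~\ref{cor:amenable}. Lemma~\ref{lem:noregular} with $i=2$ gives $\El_2(E_2)=\Omega$, so $N_1(E_2)=\Omega$ by \eqref{eq:cover}. The same lemma, again with $i=2$, now shows that $\partial T_1$ is not Borel amenable. By Corollary~\ref{cor:amenable}, this forces $m_2\mid n_2$ and $m_4\mid n_4$. So Lemma~\ref{lem:noregular} applies with $i=4$ and $J=\{2\}$. It gives $\El_2(E_4)=\Omega$, whence $N_1(E_4)=\Omega$. Finally \eqref{eq:step}, for $i=2$ and $i=4$, gives $N_1(E_3)=N_1(E_1)=\Omega$.

\smallskip
\emph{Step 2. The conclusion of Step 1 is impossible.}

The multifield $\Lambda_j(E_{i+1})$ is $E_i$-invariant by \eqref{eq:comm}, so it is contained in $\Lambda_j(E_i)$. Going around $\Z/4\Z$, we see that these four multifields are equal. Their common value $\Lambda$ is $\Gamma$-invariant and nowhere empty. Therefore
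\[\zeta=\int_{Y'}\sum_{\xi\in\Lambda(y)}\delta_\xi\,d\eta(y)\]
is a finite nonzero measure on $\partial T_j$ which does not depend on the choice of the $\Gamma$-fundamental domain $Y'$. As $\Lambda$ is $G$-equivariant, $\zeta$ is $G$-invariant.

Fix a vertex $x$ of $X$. Send $\xi\in\partial T_j$ to $(s,\pi_{j+1}(x))\in D_j$, where $s$ is the initial segment of the ray $[\pi_j(x),\xi)$. The image of $\zeta$ is a finite nonzero $G_x$-invariant measure on the countable set $D_j$. But $G_x$ is infinite and acts freely on $D_j$. This contradiction proves that $U_i=\Omega$ in the original coupling.

\smallskip
\emph{Step 3. From edge groups to vertex groups.}

Since $U_{i+1}=\Omega$, applying $\kappa_1$ gives an $E_{i+1}$-invariant field $f:\Omega\to X^{(0)}$. For $\gamma\in V_i$, the field $\omega\mapsto(f(\omega),f(\gamma\omega))$ is invariant under the infinite group $E_{i+1}\cap\gamma^{-1}E_{i+1}\gamma$. As $G$ acts freely on ordered pairs of vertices at distance at least $3$, Lemma~\ref{lem:proper} gives $d(f(\omega),f(\gamma\omega))\le2$. So for each $j$,
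\[\omega\longmapsto\{\pi_jf(\gamma\omega):\gamma\in V_i\}\]
is a $V_i$-invariant field of nonempty bounded sets. By Lemma~\ref{lem:ends}(1), $\El_1(V_i)=\El_2(V_i)=\Omega$. Applying $\kappa_1$ once more finishes the proof.
\end{proof}

\subsection{Conclusion}

The passage from vertex stabilizers to automorphisms of $\Theta$ follows \cite{Kid-me,HH}. We give it directly in terms of the coupling.

\begin{proof}[Proof of Theorem~\ref{theo:self}]
For $k\ge5$ this is \cite[Theorem~1.5]{HH}, so let $k=4$. Let $f_i$ be the fields given by Proposition~\ref{prop:elliptic}. Define $\Phi_\omega:X^{(0)}\to X^{(0)}$ by $\Phi_\omega(\gamma V_i)=f_i(\gamma^{-1}\omega)$. Exchanging the roles of $G$ and $\Gamma$ gives maps $\Psi_\omega$ in the same way. For $g\in G$ and $\gamma\in\Gamma$,
\begin{equation}\label{eq:equiv}
\Phi_{g\gamma\omega}=g\circ\Phi_\omega\circ\gamma^{-1},\qquad\Psi_{g\gamma\omega}=\gamma\circ\Psi_\omega\circ g^{-1}.
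\end{equation}

Fix a vertex $x$. The map $\omega\mapsto\Psi_\omega\Phi_\omega(x)$ is $G$-invariant and $\Gamma_x$-equivariant. It sends $\mu$ to a finite $\Gamma_x$-invariant measure on $X^{(0)}$, whose atoms have finite $\Gamma_x$-orbits. Since $\Gamma_x$ is not virtually cyclic, Theorem~\ref{theo:HH}(2) shows that $\{x\}$ is the only finite orbit. So $\Psi_\omega\Phi_\omega=\mathrm{id}$ almost everywhere, and symmetrically $\Phi_\omega\Psi_\omega=\mathrm{id}$.

Let $x,y$ be adjacent in $\Theta$. The group $\Gamma_x\cap\Gamma_y$ is nontrivial, hence infinite, and it leaves the field $\omega\mapsto(\Phi_\omega(x),\Phi_\omega(y))$ invariant. By Lemma~\ref{lem:proper}, this pair has nontrivial stabilizer in $G$ almost everywhere. So $\Phi_\omega$ preserves adjacency, and likewise so does its inverse $\Psi_\omega$. Thus $\Phi_\omega\in\Aut(\Theta)$, which equals $\hat G$ by Theorem~\ref{theo:HH}(4). By \eqref{eq:equiv}, $\omega\mapsto\Phi_\omega$ is the required map.
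\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
For $k\geq5$ this is \cite[Theorem~1.1]{HH}. For $k=4$, Theorems~\ref{theo:self} and~\ref{theo:HH}(3) allow us to apply Theorem~\ref{theo:furman}. A countable group measure equivalent to $G$ therefore maps to $\hat G$ with finite kernel and finite-index image.
\end{proof}

\section{Lattice embeddings and $W^*$-superrigidity}\label{sec:w}

As in \cite{HH}, we use a theorem of Ioana \cite[Theorem~1.1]{Ioa}. It applies to an amalgam $S*_LR$ with $[S:L]\ge2$ and $[R:L]\ge3$, in which some finite family of conjugates of $L$ has finite intersection. It states that the crossed product of any free ergodic p.m.p.\ action of such a group has a unique Cartan subalgebra up to unitary conjugacy.

In \cite{HH} the condition on conjugates is checked using hyperbolicity, so we need another argument. For Higman's group itself, see also \cite{Sch,MO}.

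\begin{lemma}\label{lem:malnormal}
Finitely many conjugates of $L_2=\langle a_1,a_3\rangle$ in $G$ have trivial intersection.
\end{lemma}

\begin{proof}
The odd hyperplane through the square $g$ is dual to $gE_1$ and $gE_3$, so it is preserved by $gL_2g^{-1}$. It is therefore enough to find finitely many odd hyperplanes with trivial common stabilizer.

Let $u=a_4^{-1}a_1a_4$. In the affine action of $V_4$ it translates by $m_4/n_4\notin\Z$, so $u\notin E_1$. Its exponent sum in $a_4$ is zero, so $u\notin E_1E_4E_1$. Hence the edges $E_1$ and $uE_1$ at the vertex $x=V_4$ are distinct, and no edge at $x$ spans a square with each of them. The carriers of the two dual hyperplanes thus share no edge at $x$. As they are convex, their intersection is $\{x\}$.

An element preserving both hyperplanes therefore fixes $\pi_2(x)$. By Lemma~\ref{lem:free}, it suffices to add three hyperplanes forming a segment in $T_1$.
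\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
For $k\ge5$, see \cite[Corollaries~1.3 and~1.4]{HH}. Let $k=4$. The deductions are standard (compare \cite[Section~4]{GH}), and we recall them.

(1) Apply Theorem~\ref{theo:furman} to $\Omega=H$, with $(g,h)x=gxh^{-1}$. The map $x\mapsto\Phi(x)\rho(x)^{-1}$ is invariant under right translations, so it is almost everywhere equal to a constant $c$. Equivariance under $G$ gives $c\rho(g)c^{-1}=g$ for $g\in G$. So $c\rho(\cdot)c^{-1}$ is the required extension.

(2) The group $G$ is a lattice in the automorphism group of the Cayley graph. Let $K$ be the compact kernel given by (1). Its orbits on vertices are finite and are permuted by $G$. So the orbit of the identity is a finite subgroup of $G$, hence trivial. Thus all orbits are points, and $K=\{1\}$.

(3) By \eqref{eq:splitting} and Lemma~\ref{lem:malnormal}, Ioana's theorem applies to $G$. By Singer's theorem \cite{Sin}, a (stable) $W^*$-equivalence with an action of a countable group $H$ therefore yields a (stable) orbit equivalence. This gives an ergodic coupling $\Omega$ whose two quotient actions are the given ones. Theorem~\ref{theo:furman} provides $\rho$ and $\Phi$, which implies virtual conjugacy \cite[Lemma~4.18]{Fur-survey}.

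Finally, let $G=\Hig_4$ and assume that the actions are orbit equivalent, so that the two fundamental domains in $\Omega$ have equal measure. By ergodicity, $\Phi$ takes values in a single double coset $Gc\rho(H)$. Conjugating $\rho$, we may assume that $c=1$. As $G$ has no proper finite-index subgroup, $G\subseteq\rho(H)$. With $B=\Phi^{-1}(1)$, the fundamental domains of $G$ and $H$ have measures $[\rho(H):G]\,\eta(B)$ and $\eta(B)/|\ker\rho|$. So $\rho$ is an isomorphism onto $G$. Then $B$ is a common fundamental domain, invariant under every $(\rho(h),h)$, and this conjugates the two actions.
\end{proof}

\section{Failure of rigidity when $|m_i|=|n_i|$}\label{sec:flexible}

In this section $k\geq4$, and $G=\Hig_\sigma$ is as in Theorem~\ref{theo:flexible}. Write $s=a_{i-1}$, $a=a_i$ and $b=a_{i+1}$. After possibly replacing $s$ by its inverse, the two relations involving $a$ can be written
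\begin{equation}\label{eq:two}
sa^ps^{-1}=a^{pr},\qquad ab^ma^{-1}=b^{\varepsilon m},
\end{equation}
with $p\ge1$, $r\ne0$ and $\varepsilon=\pm1$. Fix $d\ge3$. Let $A\cong\Z^d$ have basis $e_0,\dots,e_{d-1}$, written multiplicatively, and let $A_0=\langle e_0^p,e_1,\dots,e_{d-1}\rangle$.

We will replace $\langle a\rangle$ by $A$. Substituting orbit equivalent subgroups is a method used by Gaboriau for free products \cite{Gab}, and by Horbez and Huang for graph products \cite{HH-raag}. Here the orbit equivalence must also respect \eqref{eq:two}. We build it from odometers, in the spirit of the explicit couplings of \cite{DKLMT}.

\begin{lemma}\label{lem:odometer}
There are a standard probability space $Y$, measure-preserving automorphisms $s,a$ of $Y$, a free p.m.p.\ action of $A$ on $Y$, and homomorphisms $\theta:A_0\to A$ and $\chi:A\to\Z/2\Z$, such that the following hold almost everywhere.
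\begin{enumerate}
\item The automorphism $a$ is aperiodic and has the same orbits as $A$. For $x\in A$ and $y\in Y$, we define $c(x,y)\in\Z$ by $xy=a^{c(x,y)}y$.
\item We have $c(x,y)\equiv\chi(x)\pmod 2$, and $p$ divides $c(x,y)$ if and only if $x\in A_0$.
\item As automorphisms of $Y$, we have $sa^ps^{-1}=a^{pr}$, and $sxs^{-1}=\theta(x)$ for all $x\in A_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|r|\ge2$, let $q=r$ and $\mathcal D=\{0,\dots,|r|-1\}$. If $r=\pm1$, let $q=3$ and $\mathcal D=\{-1,0,1\}$. Identify $\mathcal D^{\mathbb N}$ with the $|q|$-adic integers by $(y_l)\mapsto\sum y_lq^l$, and call addition of $1$ the \emph{odometer}. It is aperiodic and preserves the uniform product measure. When adding $\pm1$, each carry is $\pm1$ and passes through only one value of the next digit, so almost surely finitely many digits change. Hence, off a null set, two sequences are in the same orbit exactly when they differ in finitely many places. The $q$-th power of the odometer is the odometer on $(y_1,y_2,\dots)$.

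Let $Y=\{0,\dots,p-1\}\times\mathcal D^{\Z}$, with the uniform product measure and coordinates $y_*$ and $(y_l)_{l\in\Z}$. Let $\tau$ be the odometer on $(y_0,y_1,y_2,\dots)$, and let $\tau_l$ be the odometer on $(y_l,y_{l+d},y_{l+2d},\dots)$. Let $a$ add $1$ to $y_*$ modulo $p$, and also apply $\tau$ when $y_*=p-1$. Define $e_0$ in the same way with $\tau_0$ in place of $\tau$, and let $e_l=\tau_l$ for $1\le l<d$. Then $a^p=\tau$ and $e_0^p=\tau_0$.

Both $\langle a\rangle$ and $A$ act freely. For each of them, the orbit of $y$ consists of the points obtained by changing $y_*$ and finitely many $y_l$ with $l\ge0$. This proves (1).

Let $x=\prod e_l^{u_l}$, and let $\Delta_*,\Delta_l\in\Z$ be the differences between the coordinates of $xy$ and of $y$. Then, for $1\le l<d$,
\[c(x,y)=\Delta_*+p\sum_{n\ge0}\Delta_nq^n,\qquad u_0=\Delta_*+p\sum_{n\ge0}\Delta_{nd}\,q^n,\qquad u_l=\sum_{n\ge0}\Delta_{l+nd}\,q^n.\]
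So $c(x,y)\equiv u_0\pmod p$. Since $q^n\equiv q\pmod2$ for $n\ge1$, we also have
\[c(x,y)\equiv u_0+pq\,(u_1+\dots+u_{d-1})\pmod2.\]
This defines $\chi$ and proves (2).

The automorphism $s$ will fix $y_*$. If $|r|\ge2$, let $(sy)_l=y_{l-1}$. Then $s\tau s^{-1}=\tau^r$ and $s\tau_ls^{-1}=\tau_{l+1}$, with $\tau_d=\tau_0^r$. If $r=\pm1$, let $(sy)_l=ry_l$. Then $s\tau s^{-1}=\tau^r$ and $s\tau_ls^{-1}=\tau_l^r$. In both cases $s$ conjugates $A_0=\langle\tau_0,\dots,\tau_{d-1}\rangle$ into itself, which defines $\theta$ and proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:flexible}]
Let $\mathbb F$ be the free group on the generators of $G$ other than $a$. Let $G'$ be the quotient of $A*\mathbb F$ by the defining relations of $G$ that do not involve $a$, together with
\begin{equation}\label{eq:new}
sx=\theta(x)s\quad(x\in A_0),\qquad xb^m=b^{\varepsilon^{\chi(x)}m}x\quad(x\in A).
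\end{equation}
It is enough to impose these on generators of $A_0$ and $A$, so $G'$ is finitely presented. Similarly, $G$ is the quotient of $\langle a\rangle*\mathbb F$ by the relations not involving $a$, together with the following equivalent form of \eqref{eq:two}:
\begin{equation}\label{eq:old}
sa^n=a^{rn}s\quad(n\in p\Z),\qquad a^nb^m=b^{\varepsilon^nm}a^n\quad(n\in\Z).
\end{equation}

By \eqref{eq:splitting}, the subgroup $S_i=\langle s,a,b\rangle$ is presented by \eqref{eq:two}. So it acts on the space $Y$ of Lemma~\ref{lem:odometer}, with $b$ acting trivially. Coinduce this action to $G$ and take the product with a Bernoulli shift. We obtain a free p.m.p.\ action of $G$ on a space $Z$, with an $S_i$-equivariant measure-preserving map $\pi:Z\to Y$. The formula $xz=a^{c(x,\pi(z))}z$ defines a free p.m.p.\ action of $A$ on $Z$ with the same orbits as $\langle a\rangle$. So $A*\mathbb F$ acts on $Z$ with the same orbits as $G$.

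Given $z\in Z$, we translate a word of $A*\mathbb F$ into a word of $\langle a\rangle*\mathbb F$ as follows. Apply its letters successively to $z$, and replace each letter $x\in A$, applied at a point $z'$, by $a^{c(x,\pi(z'))}$. Since $c$ is a cocycle and each $c(\cdot,y):A\to\Z$ is a bijection, this defines an isomorphism of transformation groupoids
\[(A*\mathbb F)\ltimes Z\longrightarrow(\langle a\rangle*\mathbb F)\ltimes Z.\]

Let $y=\pi(z)$, let $x\in A$, and let $n=c(x,y)$. If $x\in A_0$, then $n\in p\Z$ and
\[\theta(x)sy=sxy=sa^ny=a^{rn}sy,\]
so $c(\theta(x),sy)=rn$. For any $x\in A$ we have $\varepsilon^{\chi(x)}=\varepsilon^n$, and $\pi(b^mz)=y$. Thus, at almost every $z$, the translation matches the relations \eqref{eq:new} bijectively with the relations \eqref{eq:old}. It leaves the other relations unchanged.

It follows that the action of $A*\mathbb F$ factors through $G'$, and that the translation descends to an isomorphism $G'\ltimes Z\to G\ltimes Z$. So $G'$ acts freely on $Z$ with the same orbits as $G$. Groups with orbit equivalent free p.m.p.\ actions are measure equivalent \cite{Fur-survey}.

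The group $A\cong\Z^d$ embeds in $G'$, because it acts freely on $Z$. As $G$ is torsion-free, a virtual isomorphism between $G'$ and $G$ would embed a finite-index subgroup of $A$ in $G$. This is impossible, since $G$ does not contain $\Z^3$.
\end{proof}

\end{document}
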